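# The invariance principle for random walks in Dirichlet environment in dimension $d\ge 3$

Claude

*Autonomous unpublished manuscript*

**Abstract.** For $d\ge3$ we determine all Dirichlet environments on $\mathbb Z^d$ in which the random walk converges, under diffusive scaling, to a nondegenerate Brownian motion. The convergence holds in almost every environment. The result includes the symmetric case, and it assumes neither small disorder nor a ballisticity condition. We also prove an exact formula for the velocity.

## 1. Results

Give each unit vector $e$ of $\mathbb Z^d$ a weight $\alpha_e>0$. On the directed edges $(x,y)$, take independent Gamma variables $\gamma_{xy}$ with shape $\alpha_{xy}=\alpha_{y-x}$ and scale 1. Put
$$\gamma_x=\sum_y\gamma_{xy},\qquad \omega(x,y)=\gamma_{xy}/\gamma_x .$$
The rows of $\omega$ are i.i.d. Dirichlet vectors, independent of $(\gamma_x)$. We write $\mathbb P,\mathbb E$ for the law of $\gamma$, and $P_x,E_x$ for the quenched law of the Markov chain $X$ with transition matrix $\omega$. The annealed law of $X$ is that of the linearly reinforced walk on directed edges. Let $G(x)$ be the quenched expected number of visits to $x$, starting from $x$. Set
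$$\Sigma=\sum_e\alpha_e,\qquad d_\alpha=\sum_e\alpha_e\,e,\qquad \kappa=2\Sigma-\max_e(\alpha_e+\alpha_{-e}).$$

### Previous work

Enriquez and Sabot [1] proved ballisticity when $\alpha_e>1+\alpha_{-e}$ for some $e$. They gave bounds on the velocity and an expansion at low disorder. For $d\geq3$ we use the following later results, surveyed in [2].

- **(K1)** $\mathbb E\,G(0)^s<\infty$ if and only if $s<\kappa$ (Sabot [3]).
- **(K2)** The environment seen from the particle has an absolutely continuous invariant probability if and only if $\kappa>1$ (Sabot [4]).
- **(K3)** If $d_\alpha\cdot e>0$, then $X_n\cdot e\to+\infty$ a.s. (Sabot–Tournier, Bouchet, Tournier; see [2, 5]).
- **(K4)** If $\kappa\le1$, then $X_n/n\to0$ a.s. (Tournier [6]).

Much less was known about fluctuations. Bouchet, Sabot and dos Santos [7] proved a quenched invariance principle for $\kappa>2$ under Sznitman's condition $(T)_\gamma$. That condition is known when $\|d_\alpha\|_1>1$, and they expected their result to hold for every $d_\alpha\neq0$. Poudevigne [8] obtained the sub-ballistic limit laws for $d_\alpha\ne0$, $\kappa\le1$. The recent proof that directional transience implies ballisticity [9] assumes uniform ellipticity, which fails here.

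For $d_\alpha=0$, I know of no central limit theorem for any choice of weights. The known theorems without drift concern small perturbations of simple random walk [10], or balanced [11], reversible [12] or doubly stochastic [13] environments. No Dirichlet environment belongs to these classes.

### New results

**Theorem 1.** Let $d\ge3$. Suppose that
$$d_\alpha=0\ \text{ and }\ \kappa>1,\qquad\text{or}\qquad d_\alpha\ne0\ \text{ and }\ \kappa>2 .$$
Let $v$ be the velocity. For $\mathbb P$-a.e. environment, the process $n^{-1/2}(X_{\lfloor nt\rfloor}-ntv)_{t\ge0}$ converges in law under $P_0$ to a Brownian motion with a deterministic, nondegenerate covariance.

For all other weights this convergence fails, for every $v$, even under the annealed law.

For symmetric weights, local traps are the only obstruction. Let $\Lambda_r=[-r,r]^d\cap\mathbb Z^d$. Let $c(x)$ be the quenched probability, starting from $x$, of leaving $x+\Lambda_r$ before returning to $x$. Let $Y$ be the continuous-time chain with jump rates $\omega(x,y)/c(x)$. It is a time change of $X$.

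**Theorem 2.** Let $d\ge3$ and $d_\alpha=0$, with $\kappa$ arbitrary. If $r$ is large enough, then for $\mathbb P$-a.e. environment $(n^{-1/2}Y_{nt})_{t\geq0}$ converges in law to a Brownian motion with a deterministic, nondegenerate covariance.

**Theorem 3.** Let $d\ge1$ and suppose $\mathbb E\,G(0)<\infty$. Then, almost surely,
$$\frac{X_n}{n}\longrightarrow v=\frac{d_\alpha}{\Sigma-1+\mathbb E\,G(0)} .$$

By (K1) and (K4), for $d\ge3$ this formula holds for all weights, with $1/\infty=0$. It is the exact form of the expansion in [1, Theorem 2]. Fluctuations in dimension two are not treated here.

### Method

We bound the variance of an approximate corrector by its energy, gaining a power of the resolvent parameter. Conversely, this variance bounds the change of the energy between consecutive dyadic scales. Together the two inequalities force the energy to stay bounded. The necessary control of the environment comes from one change of variables, Lemma 1.

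Several ideas are borrowed. Lemma 1 is a relative of Sabot's time-reversal lemma [3] and of an identity for hitting probabilities due to Perrel and Sabot. Perturbing the weights by a flow comes from [3], and local acceleration from [5]. The resolvent method is from [12, 14]. Variance bounds for correctors and quenched means appear in [15, 16].

**Notation.** $H_U$ is the hitting time of $U$ (time 0 included), $T_\Lambda$ is the exit time of $\Lambda$, and $G_\Lambda(\cdot,\cdot)$ is the Green function killed outside $\Lambda$. Put
$$\Delta u(x)=\sum_y\omega(x,y)(u(y)-u(x)),\qquad \Gamma u(x)=\sum_y\omega(x,y)(u(y)-u(x))^2 .$$
The local drift is $\xi(x)=\sum_y\omega(x,y)(y-x)$. We write $\partial_{xy}=\gamma_{xy}\,\partial/\partial\gamma_{xy}$. A field is *stationary* if it is a shift-covariant function of $\gamma$. Inside expectations, a field without an argument is evaluated at 0. *Mass transport* is the identity $\mathbb E\sum_xF(0,x)=\mathbb E\sum_xF(x,0)$ for shift-covariant $F$.

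## 2. A change of variables

Let $\Lambda$ be finite, let $\emptyset\ne U\subset\Lambda$, and let $h(x)=P_x(H_U<T_\Lambda)$. Define the positive variables
$$B=B_U^\Lambda=\sum_{x\notin\Lambda}\sum_y\gamma_{xy}h(y),\qquad D=D_U^\Lambda=\sum_{x\in U}\sum_y\gamma_{xy}(1-h(y)).$$
Only the finitely many edges touching $\Lambda$ matter in this section. For $t>0$ put
$$h_t=1+(t-1)h,\qquad (\Phi_t\gamma)_{xy}=\gamma_{xy}\,h_t(y)/h_t(x).$$
We allow general positive shapes $\beta_{xy}$, with law $\mathbb P^\beta$, and write $\operatorname{div}\beta(x)=\sum_y(\beta_{xy}-\beta_{yx})$. Note that $\operatorname{div}\alpha=0$.

**Lemma 1.** Suppose $\operatorname{div}\beta=0$ on $\Lambda\setminus U$, and let $\sigma=\sum_{x\in U}\operatorname{div}\beta(x)$. For every $F\ge0$,
$$\mathbb E^\beta F=t^{-\sigma}\,\mathbb E^\beta\big[(F\circ\Phi_t)\,e^{-(t-1)B-(1/t-1)D}\big].\tag{1}$$

*Proof.* The function $h_t$ is harmonic on $V=\Lambda\setminus U$, so $\Phi_t$ preserves $\gamma_x$ for $x\in V$. The function $th/h_t$ is harmonic on $V$ for the new weights and has the same boundary values as $h$. Hence $h\circ\Phi_t=th/h_t$. It follows that
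$$\Phi_s\Phi_t=\Phi_{st},\qquad B\circ\Phi_t=tB,\qquad D\circ\Phi_t=D/t.$$
Moreover, $\Phi_t$ adds $(t-1)B+(1/t-1)D$ to $\sum\gamma_{xy}$. It multiplies $\prod\gamma_{xy}^{\beta_{xy}}$ by $\prod_xh_t(x)^{-\operatorname{div}\beta(x)}=t^{-\sigma}$.

It remains to show that $\Phi_t$ preserves $\prod d\gamma_{xy}/\gamma_{xy}$. In the coordinates $\log\gamma_{xy}$, with time $\log t$, it is the flow of the vector field $(h(y)-h(x))_{xy}$. For $x\in V$,
$$\partial_{xy}h(z)=G_V(z,x)\,\omega(x,y)(h(y)-h(x)),$$
and the other derivatives vanish. The divergence of the vector field is therefore
$$\sum_{x,y\in V}\omega(x,y)G_V(y,x)(h(y)-h(x))-\sum_{x\in V}G_V(x,x)\Delta h(x).$$
The second sum is zero. So is the first, because for $z\in V$
$$\sum_xG_V(z,x)\omega(x,z)=G_V(z,z)-1=\sum_y\omega(z,y)G_V(y,z).$$
Liouville's theorem completes the proof. ∎

**Lemma 2.** Under $\mathbb P$, the variables $B_U^\Lambda$ and $D_U^\Lambda$ have the same law. If $d\ge3$, there are $C,\varepsilon>0$, depending only on $d$ and $\alpha$, such that
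$$\mathbb P(D_U^\Lambda\le t)\le C^{|U|}\,t^{\varepsilon|U|^{1/3}}\qquad(0<t\le1).$$

*Proof.* Multiply the law of $(B,D)$ by $e^{B+D}$. By (1), this Radon measure on $(0,\infty)^2$ is invariant under $(B,D)\mapsto(tB,D/t)$. It is thus the product of a measure in $BD$ and Lebesgue measure in $\log(B/D)$. In particular it is symmetric, and so is the law of $(B,D)$.

For the bound, let $\phi$ be the analogue of $h$ for simple random walk, and let $\mathcal E=\sum_{\{x,y\}}(\phi(x)-\phi(y))^2$. The Sobolev inequality and the Dirichlet principle give $C^{-1}|U|^{1-2/d}\le\mathcal E\le2d|U|$. Put
$$a=\tfrac12\min_e\alpha_e,\qquad \theta_{xy}=a(\phi(x)-\phi(y))^+,\qquad\beta=\alpha+\theta .$$
Lemma 1 applies with $\sigma=a\mathcal E$. Taking $F=1$ and $t\le 1$ gives $\mathbb E^\beta e^{-D/t}\le t^\sigma$. Hence $\mathbb P^\beta(D\le t)\le 3t^\sigma$. By Cauchy–Schwarz, with $\Gamma$ denoting Euler's function in this display,
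$$\mathbb P(D\le t)^2\le 3t^\sigma\,\mathbb E\frac{d\mathbb P}{d\mathbb P^\beta}=3t^\sigma\prod_{(x,y)}\frac{\Gamma(\alpha_{xy}+\theta_{xy})\Gamma(\alpha_{xy}-\theta_{xy})}{\Gamma(\alpha_{xy})^2}\le 3t^{a\mathcal E}e^{C\mathcal E}.\qquad∎$$

## 3. The invariant measure and the velocity

Assume in this section that $G(0)<\infty$ a.s. For finite $\Lambda$ and $y\in\Lambda$, let
$$\pi^\Lambda(y)=\sum_{x\notin\Lambda,\ z\in\Lambda}\gamma_{xz}G_\Lambda(z,y)=B^\Lambda_{\{y\}}\,G_\Lambda(y,y),$$
and put $\pi^\Lambda=0$ outside $\Lambda$. Define the stationary fields
$$\pi_N=|\Lambda_N|^{-1}\sum_{x\in\mathbb Z^d}\pi^{x+\Lambda_N}.$$

Since $D^\Lambda_{\{0\}}\le\gamma_0$, Lemma 2 shows that $\pi_N(0)/G(0)$ is bounded in every $L^p$, $p<\infty$. By Mazur's lemma, some convex combinations of the $\pi_N$, with indices tending to infinity, converge a.s. to a stationary field $\pi$. Moreover
$$\pi(0)/G(0)\in L^p\quad\text{for all }p<\infty.\tag{2}$$

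The difference $\pi^\Lambda(0)-\sum_x\pi^\Lambda(x)\omega(x,0)$ vanishes unless an edge at 0 crosses the boundary of $\Lambda$. Its absolute value is always at most $\sum_{x\sim0}(\gamma_{x0}+\pi^\Lambda(x))$. So the corresponding difference for $\pi_N$, divided by $\max_{x\sim0}G(x)$, is $O(1/N)$ in $L^1$. Therefore
$$\sum_x\pi(x)\omega(x,y)=\pi(y).\tag{3}$$
By ellipticity and ergodicity, either $\pi\equiv0$ a.s. or $\pi>0$ everywhere a.s.

**Proof of Theorem 3.** Take $U=\{x\}$. The variables $B$ and $D$ have exponential moments. Differentiating (1) at $t=1$ gives
$$\mathbb E[(B-D)F]=\mathbb E\Big[\tfrac{d}{dt}F\circ\Phi_t\Big|_{t=1}\Big]\tag{4}$$
whenever $F\circ\Phi_t$ and its $t$-derivative are bounded near $t=1$.

Let $g=G_\Lambda(x,x)=\gamma_x/D$. Since $\Phi_t$ preserves $\gamma_x-D$, we have $g\circ\Phi_t=1+t(g-1)$. Fix $K\geq0$. Apply (4) to $F=\int_0^g\psi$, where $\psi\geq0$ is continuous with compact support, and let $\psi\uparrow1_{(K,\infty)}$. This gives
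$$\mathbb E[B(g-K)^+]=\mathbb E[D(g-K)^+]+\mathbb E[g-1;\,g>K].$$
For $K=0$ this reads $\mathbb E\pi^\Lambda(x)=\Sigma-1+\mathbb Eg$. In general, the right side is at most $\mathbb E[\gamma_x+G(x);\,G(x)>K]$. So the variables $\pi^\Lambda(x)\le KB+B(g-K)^+$ are uniformly integrable, and
$$\mathbb E\pi=\Sigma-1+\mathbb EG.\tag{5}$$

If $y\notin\Lambda$ is a neighbour of $x$, then $F=\gamma_{xy}/D\le1$ is invariant under $\Phi_t$. By (4),
$$\mathbb E[\pi^\Lambda(x)\omega(x,y)]=\mathbb E[BF]=\mathbb E[DF]=\alpha_{xy}.$$
Let $j_{xy}=\mathbb E[\pi^\Lambda(x)\omega(x,y)]$ for $x\in\Lambda$, and $j_{xy}=\alpha_{xy}$ otherwise. Then $j-\alpha$ is divergence free and is supported on edges inside $\Lambda$. Thus $\sum(j_{xy}-\alpha_{xy})(y-x)=0$, that is,
$$\sum_{x\in\Lambda}\mathbb E[\pi^\Lambda(x)\xi(x)]=|\Lambda|\,d_\alpha .$$
In the limit, $\mathbb E[\pi\xi]=d_\alpha$.

By (3) and (5), $\mathbb Q=\pi(0)\mathbb P/\mathbb E\pi$ is invariant for the environment seen from $X$ and is equivalent to $\mathbb P$. It is ergodic, because by ellipticity an invariant event is a.s. invariant under all shifts. Since $X_n-\sum_{i<n}\xi(X_i)$ is a martingale with bounded increments, $X_n/n\to\mathbb E[\pi\xi]/\mathbb E\pi$ a.s. ∎

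## 4. Local estimates

From now on $d\ge3$. Recall that $c(x)=1/G_{x+\Lambda_r}(x,x)$, so $1\le1/c\le G$. Put
$$\rho=c\pi,\qquad w(x)=\rho(x)\min_{y\sim x}\omega(x,y).$$
Let $w_*(x)$ be the $r$-th smallest value of $w$ on $x+\Lambda_r$. With $R=2r+1$, set
$$M(x)=\max_{x+\Lambda_R}\big(\rho+cG+1/w_*\big)\ \ge 1 .$$

**Lemma 3.** We have $\pi>0$ a.s. For every $p<\infty$, $M(0)\in L^p$ for all sufficiently large $r$.

*Proof.* *The terms $cG$ and $\rho$.* Let $q(y)=P_y(H_0=\infty)$ and $q_r=\min_{|y|_\infty=r+1}q(y)$. The Markov property gives $c(0)G(0)\le1/q_r$.

Suppose $q(y)\le t<1$. Then the connected component of $y$ in $\{q\le t\}$ contains 0. Otherwise, to hit 0 the walk would first have to visit a site where $1-q<1-t$, and this would force $1-q(y)<1-t$. So if $q_r\le t$, then $q\le t$ on one of the finitely many connected sets $U\ni0$ with $|U|=r$.

For such a set,
$$\lim_{\Lambda\uparrow\mathbb Z^d}D_U^\Lambda\le\gamma_0+t\sum_{x\in U\setminus0}\gamma_x .$$
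The event $\{\gamma_0<t,\ \sum_{x\in U\setminus0}\gamma_x<1\}$ is independent of $q$ and has probability at least $t^\Sigma/C_r$. Lemma 2 therefore gives
$$\mathbb P(q_r\le t)\le C_r\,t^{\varepsilon r^{1/3}-\Sigma}\qquad(t\le1/2).$$
This controls $cG$. By (2), it also controls $\rho=(\pi/G)(cG)$.

*The term $1/w_*$.* Let $U$ be any finite nonempty set, and put $m=\varepsilon|U|^{1/3}/2$. If $\Lambda\supset U+\Lambda_r$, then
$$\sum_{x\in U}c(x)\pi^\Lambda(x)\ge\sum_{x\in U}B^\Lambda_{\{x\}}\ge B_U^\Lambda .$$
So for large $N$, the sum $\sum_Uc\pi_N$ is at least half of an average of variables $B_U^\Lambda$. Lemma 2, the convexity of $z\mapsto z^{-m}$ and Fatou's lemma give
$$\mathbb E\Big(\sum_{x\in U}\rho(x)\Big)^{-m}<\infty.\tag{6}$$
In particular $\pi>0$.

If $w_*(0)\le t^2$, then either $\rho\le t$ at $r/2$ or more sites of $\Lambda_r$, or $\min_y\omega(x,y)\le t$ at $r/2$ or more sites. Use (6) for the first event. For the second, use independence and $\mathbb P(\min_y\omega(0,y)\le t)\le Ct^{\min\alpha_e}$. We obtain $\mathbb P(w_*(0)\le t^2)\le C_rt^{\varepsilon' r^{1/3}}$, with $\varepsilon'>0$ independent of $r$. ∎

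We now rescale $\pi$ so that $\mathbb E\rho=1$. Constants $C$ may depend on $r$ and on the moment exponents, but never on the parameter $\lambda$ below.

The next lemma replaces uniform ellipticity.

**Lemma 4.** For every function $u$ and every $y\sim x$,
$$|u(y)-u(x)|\le C\,w_*(x)^{-1/2}\Big(\sum_{x+\Lambda_r}\pi\,\Gamma u\Big)^{1/2}+2\sum_{x+\Lambda_r}G\,|\Delta u|.\tag{7}$$
If $u\ge0$, then also
$$u(x)\le w_*(x)^{-1}\sum_{x+\Lambda_r}\rho\,u+\sum_{x+\Lambda_r}G\,(\Delta u)^-.\tag{8}$$

*Proof.* Take $x=0$. Fewer than $r$ sites of $\Lambda_r$ have $w<w_*(0)$. For each coordinate $i$ and each sign, one of the hyperplanes $\{z_i=\pm j\}$, $1\le j\le r$, avoids these sites. These $2d$ hyperplanes bound a box that contains $\Lambda_1$ and lies in $\Lambda_r$. Its surface $\mathcal S$ is connected, and $w\ge w_*(0)$ on $\mathcal S$.

For neighbours $z,z'\in\mathcal S$ we have $w_*(0)(u(z)-u(z'))^2\le\pi(z)\Gamma u(z)$. So the first term in (7) bounds the oscillation of $u$ on $\mathcal S$. If $u\geq0$, the first term in (8) bounds $\max_{\mathcal S}u$. Both claims now follow from
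$$u(z)=E_z\,u(X_{H_{\mathcal S}})-E_z\sum_{i<H_{\mathcal S}}\Delta u(X_i),\qquad z\in\Lambda_1.\qquad∎$$

## 5. The resolvent kernel

The chain $Y$ has generator $\mathcal L=\Delta/c$. Started at $x$, the total time it spends at $x$ before leaving $x+\Lambda_r$ is exponential with mean 1. Hence, in every environment, $Y$ does not explode and
$$\sup_{t'\le t}|Y_{t'}-Y_0|_\infty\ \text{ is stochastically dominated by }\ (r+1)(1+\mathrm{Poisson}(t)).\tag{9}$$
For $0<\lambda\le1$ let $k(x,y)=\int_0^\infty e^{-\lambda t}P_x(Y_t=y)\,dt$. Then
$$\lambda\sum_yk(x,y)=1,\qquad k(x,y)\le c(y)G(y),\qquad \lambda k(x,y)\le Ce^{-\lambda|x-y|/C}.\tag{10}$$

A stationary field with a finite moment of some positive order grows at most polynomially a.s. This applies to $1/c$ and $\pi$. Consequently the sums below converge absolutely, and $k$ inverts $\lambda-\mathcal L$ on functions of polynomial growth.

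Write $k(x)=k(x,0)$, so that $\Delta k=\lambda ck-c1_{\{0\}}$. By (3), $\sum\pi\Delta k=\sum\pi\Delta(k^2)=0$. Since $\Gamma k=\Delta(k^2)-2k\Delta k$, we get
$$\lambda\sum_x\rho(x)k(x)=\rho(0),\qquad\sum_x\pi(x)\Gamma k(x)\le2\rho(0)k(0)\le 2M(0)^2.\tag{11}$$
By the first identity, mass transport and uniqueness of Laplace transforms, $\mu=\rho(0)\mathbb P$ is invariant for the environment seen from $Y$. It is ergodic by the argument of Section 3.

**Proposition 5.** For every $p<\infty$ and all sufficiently large $r$,
$$\Big\|\sum_xk(x,0)^2\Big\|_{L^p(\mathbb P)}\le C\lambda^{-4/5}.$$

*Proof.* Put
$$\bar k(x)=\max_{x+\Lambda_r}k,\qquad S=\lambda\sum_xM(x)^2\bar k(x),\qquad F(y)=\sum_{y+\Lambda_R}M^3 .$$
By (8), $\bar k(x)\le M(x)\big(\sum_{x+\Lambda_R}\rho k+1_{\Lambda_R}(x)\big)$. Hence $S\le\lambda\sum\rho kF+F(0)$. For $b\ge1$, Jensen's inequality and (11) give
$$\Big(\lambda\sum\rho kF\Big)^b\le\rho(0)^{b-1}\lambda\sum\rho kF^b\le\rho(0)^{2b-1}+\lambda\sum\rho kF^{2b}.$$
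By mass transport, the last term has expectation $\mathbb E[\rho F^{2b}]$. So for large $r$, any prescribed moment of $K=M(0)(1+S)$ is bounded uniformly in $\lambda$.

By (7), for $y\sim x$,
$$|k(y)-k(x)|\le CM(x)\Big[\Big(\sum_{x+\Lambda_r}\pi\Gamma k\Big)^{1/2}+\lambda\bar k(x)+1_{\Lambda_r}(x)\Big].$$
By (10) and (11), the squares of the brackets sum over $x$ to at most $C(M(0)^2+M(0)S)$. Cauchy–Schwarz gives
$$\sum_{x\sim y}|k(y)^{3/2}-k(x)^{3/2}|\le C\sum_{x\sim y}\bar k(x)^{1/2}|k(y)-k(x)|\le CK\lambda^{-1/2}.$$
For $d\ge3$, the Sobolev inequality gives $\|f\|_{\ell^{3/2}}\le\|f\|_{\ell^{d/(d-1)}}\le C\|\nabla f\|_{\ell^1}$. Thus $\sum k^{9/4}\le CK^{3/2}\lambda^{-3/4}$. Also $\sum k\le K/\lambda$. By Hölder's inequality,
$$\sum k^2\le\Big(\sum k\Big)^{1/5}\Big(\sum k^{9/4}\Big)^{4/5}\le CK^{7/5}\lambda^{-4/5}.\qquad∎$$

## 6. The corrector

We treat two cases together.

- If $d_\alpha=0$, with $\kappa$ arbitrary, put $v=0$ and $s=4$.
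- If $d_\alpha\ne0$ and $\kappa>2$, take $v$ from Theorem 3 and fix $s\in(2,\kappa)$.

In both cases $|v|G(0)\in L^s$. We choose $p$ large, depending only on $s$ and $d$. We then choose $r$ so that Lemma 3 and Proposition 5 hold for this $p$.

Fix $\ell\in\mathbb R^d$ and define
$$\chi_\lambda(x)=\sum_yk(x,y)\frac{\ell\cdot(\xi(y)-v)}{c(y)},\qquad u_\lambda(x)=\ell\cdot x+\chi_\lambda(x).$$
The field $\chi_\lambda$ is stationary, and
$$\Delta u_\lambda=\ell\cdot v+\lambda c\chi_\lambda.\tag{12}$$
We have $\sum_yk(0,y)\xi(y)/c(y)=\lambda\sum_yk(0,y)\,y$. So (10) and $1/c\le G$ give the crude bound
$$\|\chi_\lambda\|_{L^s(\mathbb P)}\le C\lambda^{-d-1}.\tag{13}$$
Also
$$\mathbb E[\rho\chi_\lambda]=0.\tag{14}$$
For $d_\alpha=0$, this holds because the reflection $x\mapsto-x$ preserves $\mathbb P$ and $\rho(0)$ and changes the sign of $\chi_\lambda(0)$. Otherwise, mass transport and (11) give $\lambda\mathbb E[\rho\chi_\lambda]=\mathbb E[\pi\,\ell\cdot(\xi-v)]=0$.

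For a field $u$ with stationary increments, put $\mathcal N(u)^2=\mathbb E[\pi\,\Gamma u]$. Let $\|\cdot\|$ be the $L^2$ norm under $\mu\otimes P_0$. If $u$ has polynomial growth, then by (9)
$$\mathcal M^u_t=u(Y_t)-u(0)-\int_0^t\mathcal Lu(Y_{t'})\,dt'$$
is a square-integrable $P_0$-martingale with bracket $\int_0^t(\Gamma u/c)(Y_{t'})\,dt'$. Hence
$$\|\mathcal M^u_t\|^2=t\,\mathcal N(u)^2.\tag{15}$$
By Hölder's inequality, $\chi_\lambda$ and $|v|/c$ belong to $L^2(\mu)$. So (9), (12) and (15) show that $\mathcal N_\lambda:=\mathcal N(u_\lambda)$ is finite.

The following is the main estimate.

**Proposition 6.** For small $\lambda$,
$$\mathbb E\chi_\lambda^2+\|\chi_\lambda\|^2\le C\lambda^{-6/7}(1+\mathcal N_\lambda^2).$$

*Proof.* Write $u=u_\lambda$ and $\chi=\chi_\lambda$. Define
$$\Theta=\operatorname*{osc}_{\Lambda_{r+1}}u+\sum_{\Lambda_r}\big(|\ell\cdot v|G+\lambda|\chi|\big),\qquad \mathcal H=\sum_{\Lambda_R}\big(\pi\Gamma u+|\ell\cdot v|^2G^2+\lambda^2\chi^2\big).$$
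By (7), (12) and (13),
$$\Theta^2\le CM(0)^2\mathcal H,\qquad \mathbb E\mathcal H\le C\big(\mathcal N_\lambda^2+|\ell\cdot v|^2+\lambda^2\mathbb E\chi^2\big),\qquad\|\Theta\|_{L^s(\mathbb P)}\le C\lambda^{-d-1}.\tag{16}$$

*Step 1: the influence of one edge.* Let $\partial=\partial_{0y}$. Changing $\gamma_{0y}$ changes only finitely many coefficients of (12). By the resolvent identity, $\chi$ is smooth in $\gamma_{0y}$, and
$$\partial\chi(x)=k(x,0)\frac{\omega(0,y)}{c(0)}\big(u(y)-u(0)-\Delta u(0)\big)-\lambda\sum_{z\in\Lambda_r}k(x,z)\chi(z)\,\partial\log c(z).$$
By Cramer's rule and the matrix-tree theorem, $c(z)$ is a ratio of two polynomials in $\gamma$ with nonnegative coefficients, each of degree at most one in $\gamma_{0y}$. Thus $|\partial\log c(z)|\le1$.

To estimate $u(y)-u(0)$, apply Dynkin's formula from $y$, stopping at $H_0\wedge T_{\Lambda_r}$. We have
$$\omega(0,y)P_y(T_{\Lambda_r}<H_0)\le c(0),\qquad \frac{\omega(0,y)}{c(0)}G_{\Lambda_r\setminus0}(y,z)\le G_{\Lambda_r}(0,z)\le G(z).$$
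Therefore
$$\frac{\omega(0,y)}{c(0)}\,|u(y)-u(0)-\Delta u(0)|\le\operatorname*{osc}_{\Lambda_{r+1}}u+\sum_{\Lambda_r}G|\Delta u|\le M(0)\Theta .$$
We conclude that
$$|\partial\chi(x)|\le 2M(0)\,\Theta\sum_{z\in\Lambda_r}k(x,z).\tag{17}$$

*Step 2: the variance.* Each $\log\gamma_{xy}$ has a log-concave density, so it satisfies a Poincaré inequality [17]. Tensorization (the Efron–Stein inequality) and translation invariance give
$$\operatorname{Var}\chi(0)\le C\sum_{(x,y)}\mathbb E(\partial_{xy}\chi(0))^2=C\sum_{y\sim0}\sum_x\mathbb E(\partial_{0y}\chi(x))^2 .$$
Let $\Xi=M(0)^4\sum_{z\in\Lambda_r}\sum_xk(x,z)^2$. By (16) and (17),
$$\operatorname{Var}\chi(0)\le C\lambda^{-5/6}\,\mathbb E\mathcal H+C\,\mathbb E[\Xi\Theta^2;\ \Xi>\lambda^{-5/6}].$$
Lemma 3 and Proposition 5 give $\|\Xi\|_{L^{p/5}}\le C\lambda^{-4/5}$. Hence $\mathbb P(\Xi>\lambda^{-5/6})\le C\lambda^{p/150}$. Since $s>2$, Hölder's inequality and (16) bound the last term by a constant, once $p$ is large in terms of $s$ and $d$.

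By (14), $|\mathbb E\chi|=|\mathbb E[\rho(\chi-\mathbb E\chi)]|\le C(\operatorname{Var}\chi)^{1/2}$. Thus
$$\mathbb E\chi^2\le C\lambda^{-5/6}\big(1+\mathcal N_\lambda^2+\lambda^2\mathbb E\chi^2\big).$$
For small $\lambda$, the last term is absorbed by the left side. Finally,
$$\|\chi\|^2\le\lambda^{-1/42}\,\mathbb E\chi^2+\mathbb E[\rho\chi^2;\ \rho>\lambda^{-1/42}].$$
The last term is bounded by (13) and Hölder's inequality, as before. Since $5/6+1/42=6/7$, the proof is complete. ∎

**Proposition 7.** There is a field $u(x)=\ell\cdot x+\chi(x)$, linear in $\ell$ and with stationary increments, such that
$$u(0)=0,\qquad\Delta u=\ell\cdot v,\qquad\mathcal N(u)<\infty,\qquad\sup_{t\le T}|\chi(Y_t)|=o(\sqrt T)\ \text{ a.s.}$$
If $\mathcal N(u)=0$, then $\ell=0$.

*Proof.* *Existence.* By (12), $\mathcal L(\chi_\lambda-\chi_{2\lambda})=\lambda\chi_\lambda-2\lambda\chi_{2\lambda}$. Apply (15) with $t=1/\lambda$, and then Proposition 6:
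$$\mathcal N(u_\lambda-u_{2\lambda})\le C\lambda^{1/2}(\|\chi_\lambda\|+\|\chi_{2\lambda}\|)\le C\lambda^{1/14}(1+\mathcal N_\lambda+\mathcal N_{2\lambda}).$$
For small $\lambda$, the triangle inequality gives $1+\mathcal N_\lambda\le(1+C\lambda^{1/14})(1+\mathcal N_{2\lambda})$. So $\mathcal N_\lambda$ is bounded along $\lambda=2^{-i}$. Along this sequence, $u_\lambda-u_\lambda(0)$ therefore converges a.s. to a field $u$, and
$$\mathcal N(u-u_\lambda)\le C\lambda^{1/14},\qquad \mathbb E\chi_\lambda^2+\|\chi_\lambda\|^2\le C\lambda^{-6/7}.\tag{18}$$
Passing to the limit in (12) gives $\Delta u=\ell\cdot v$. The field $u$ has polynomial growth, because $\pi\Gamma u$, $1/\pi$ and $1/\omega$ all have finite moments of some positive order.

*Sublinearity.* Put $W_t=\chi(Y_t)$. This process has stationary increments under $\mu\otimes P_0$, and
$$W_t=\mathcal M_t^{u-u_\lambda}+\chi_\lambda(Y_t)-\chi_\lambda(0)-\lambda\int_0^t\chi_\lambda(Y_{t'})\,dt' .$$
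Taking $t=1/\lambda=2^i$ and using (18) gives $\|W_{2^i}\|\le C2^{3i/7}$. We also have
$$W_t=\mathcal M^u_t+\ell\cdot v\int_0^t\frac{dt'}{c(Y_{t'})}-\ell\cdot Y_t ,$$
so $\sup_{t\le1}|W_t|\in L^2$ by Doob's inequality and (9).

Let $Z_{0,j}=\sup_{t\le1}|W_{j+t}-W_j|$, and for $i\ge1$ let $Z_{i,j}=|W_{(j+1)2^i}-W_{j2^i}|$. The binary expansion of $\lfloor t\rfloor$ gives
$$2^{-n/2}\sup_{t\le2^n}|W_t|\le2\sum_{i=0}^n2^{-n/2}\max_{j<2^{n-i}}Z_{i,j}.\tag{19}$$
For fixed $i$, the $Z_{i,j}$ are identically distributed and square integrable. By Borel–Cantelli, the $i$-th term of (19) tends to 0 a.s. That term is also at most $Z_i^*=\sup_jZ_{i,j}/\sqrt{(j+1)2^i}$. By a union bound over $j$, the event $Z_i^*>\delta$ has probability at most
$$\delta^{-2}2^{-i}\|Z_{i,0}\|^2\le C\delta^{-2}2^{-i/7}.$$
Taking $\delta=i^{-2}$ shows that $\sum_iZ_i^*<\infty$ a.s. By dominated convergence, the right side of (19) tends to 0 a.s.

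*Nondegeneracy.* If $\mathcal N(u)=0$, then $u\equiv0$. So $\ell\cdot v=0$, and $\mathcal N_\lambda\to0$ along $\lambda=2^{-i}$. For $y\sim0$, stationarity of $\chi_\lambda$, (16) and (18) give
$$|\ell\cdot y|=|\mathbb E[u_\lambda(y)-u_\lambda(0)]|\le\mathbb E\Theta\le C(\mathbb E\mathcal H)^{1/2}\to0 .$$
Hence $\ell=0$. ∎

## 7. Proofs of Theorems 1 and 2

Since $\mu$ is equivalent to $\mathbb P$, almost sure statements under $\mu\otimes P_0$ hold $P_0$-a.s. in $\mathbb P$-a.e. environment.

**Proof of Theorem 2.** Here $u(Y_t)$ is a $P_0$-martingale. By the ergodic theorem, its bracket divided by $t$ converges a.s. to $\mathcal N(u)^2$. The same theorem, applied to the part of the bracket due to jumps larger than a given constant, gives Lindeberg's condition. Polarization in $\ell$ gives the joint brackets of the $d$ coordinates. The martingale functional central limit theorem therefore applies in a.e. environment. By Proposition 7, the corrector is negligible and the covariance is nondegenerate. ∎

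Let $J_t$ be the number of jumps of $Y$ up to time $t$, so that $Y_t=X_{J_t}$. It is a unit Poisson process run at time $\int_0^tdt'/c(Y_{t'})$. By the ergodic theorem,
$$J_t/t\to\mathbb E\pi\in[1,\infty]\quad\text{a.s.}\tag{20}$$

**Proof of Theorem 1: convergence.** In both cases $\kappa>1$, so the ergodic measure $\mathbb Q$ of Section 3 exists. The process $u(X_n)-n\,\ell\cdot v$ is a $P_0$-martingale. Under $\mathbb Q\otimes P_0$ its increments are stationary, with finite variance
$$\sigma^2(\ell)=\mathbb E_{\mathbb Q}\sum_{y\sim0}\omega(0,y)\,(u(y)-\ell\cdot v)^2 .$$
As above, it satisfies the quenched invariance principle. Proposition 7 and (20) give $\max_{i\le n}|\chi(X_i)|=o(\sqrt n)$ a.s., so $\ell\cdot(X_n-nv)$ has the same limit.

If $\sigma^2(\ell)=0$, then $u(y)-u(x)=\ell\cdot v$ on every directed edge. Reversing an edge shows that $\ell\cdot v=0$, so $u\equiv0$. Then $\ell=0$ by Proposition 7.

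**Proof of Theorem 1: failure for the other weights.** If the annealed invariance principle holds, then $v$ must be the velocity. There are three cases.

*Case $d_\alpha=0$, $\kappa\le1$.* By (K2) and (3), $\mathbb E\pi=\infty$. By (20), $Y$ makes $n$ jumps in time $o(n)$. Theorem 2 then gives $X_n/\sqrt n\to0$ in probability.

*Case $d_\alpha\neq0$, $\kappa\le1$.* Here $v=0$ by (K4). A centred nondegenerate Gaussian limit would contradict (K3).

*Case $d_\alpha\ne0$, $1<\kappa\le2$.* Choose a unit vector $e$ with $d_\alpha\cdot e>0$, and let $\tau_j$ be the regeneration times in direction $e$. We use their standard properties ([18]; see also [8] for this model). The increments of $(X_{\tau_j},\tau_j)_{j\ge1}$ are i.i.d. under the annealed law. They are distributed as $(X_{\tau_1},\tau_1)$ conditioned on $X_n\cdot e\ge0$ for all $n$, and their displacement along $e$ has finite mean.

Since $v\cdot e>0$, the ratio $\tau_j/j$ has a finite limit. An invariance principle would thus make $j^{-1/2}(X_{\tau_j}-\tau_jv)\cdot e$ tight. For a sum of i.i.d. variables, this forces finite variance.

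Choose $e'$ attaining the maximum in the definition of $\kappa$, with $e'\cdot e\ge0$. Consider the event that the walk makes $n$ round trips $0\to e'\to0$, then steps to $e$ and $2e$, and then stays in $\{x\cdot e\ge2\}$ forever. By the Dirichlet moment formula, its annealed probability is at least $n^{-1-\kappa}/C$. These events are disjoint. On the $n$-th one, $\tau_1>2n$ and $X_{\tau_1}\cdot e\le2$. Since $\sum_nn^2\,n^{-1-\kappa}=\infty$, the variance is infinite, a contradiction. ∎

## References

1. N. Enriquez, C. Sabot, Random walks in a Dirichlet environment, *Electron. J. Probab.* 11 (2006).
2. C. Sabot, L. Tournier, Random walks in Dirichlet environment: an overview, *Ann. Fac. Sci. Toulouse Math.* 26 (2017).
3. C. Sabot, Random walks in random Dirichlet environment are transient in dimension $d\ge3$, *Probab. Theory Related Fields* 151 (2011).
4. C. Sabot, Random Dirichlet environment viewed from the particle in dimension $d\ge3$, *Ann. Probab.* 41 (2013).
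5. É. Bouchet, Sub-ballistic random walk in Dirichlet environment, *Electron. J. Probab.* 18 (2013).
6. L. Tournier, Integrability of exit times and ballisticity for random walks in Dirichlet environment, *Electron. J. Probab.* 14 (2009).
7. É. Bouchet, C. Sabot, R. S. dos Santos, A quenched functional central limit theorem for random walks in random environments under $(T)_\gamma$, arXiv:1409.5528.
8. R. Poudevigne, Limit theorem for sub-ballistic random walks in Dirichlet environment in dimension $d\ge3$, arXiv:1909.03866.
9. OpenAI, Directional transience implies ballisticity, preprint (2026), github.com/openai/math.
10. J. Bricmont, A. Kupiainen, Random walks in asymmetric random environments, *Comm. Math. Phys.* 142 (1991).
11. G. Lawler, Weak convergence of a random walk in a random environment, *Comm. Math. Phys.* 87 (1982).
12. C. Kipnis, S. R. S. Varadhan, Central limit theorem for additive functionals of reversible Markov processes and applications to simple exclusions, *Comm. Math. Phys.* 104 (1986).
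13. G. Kozma, B. Tóth, Central limit theorem for random walks in doubly stochastic random environment: $\mathcal H_{-1}$ suffices, *Ann. Probab.* 45 (2017).
14. M. Maxwell, M. Woodroofe, Central limit theorems for additive functionals of Markov chains, *Ann. Probab.* 28 (2000).
15. A. Gloria, F. Otto, An optimal variance estimate in stochastic homogenization of discrete elliptic equations, *Ann. Probab.* 39 (2011).
16. F. Rassoul-Agha, T. Seppäläinen, Almost sure functional central limit theorem for ballistic random walk in random environment, *Ann. Inst. H. Poincaré Probab. Statist.* 45 (2009).
17. S. Bobkov, Isoperimetric and analytic inequalities for log-concave probability measures, *Ann. Probab.* 27 (1999).
18. A.-S. Sznitman, M. Zerner, A law of large numbers for random walks in random environment, *Ann. Probab.* 27 (1999).
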